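\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=14.5cm,totalheight=22cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hit}{\mathrm{Hit}_3(S)}
\newcommand{\Mix}{\mathrm{Mix}^{+}_3(S)}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\CR}{\mathrm{cr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}

\title{Limits of Hitchin representations in $\SL(3,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

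\begin{document}

\begin{abstract}
We identify the boundary of the Weyl chamber length compactification of the $\SL(3,\R)$-Hitchin component with a space of asymmetric mixed structures, and we prove that this compactification is a closed ball. Along the way, we show that the Finsler metrics induced by cubic differentials are open and dense in the boundary, as conjectured by Reid, and we compare the limits of eigenvalues with the limits of Blaschke metrics.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $S$ be a closed oriented surface with Euler characteristic $\chi<0$ and fundamental group $\Gamma$. Thurston's compactification of Teichm\"uller space has three features: it records the relative growth of lengths, its boundary points are geometric objects on $S$, and it is a closed ball. It is natural to look for the same picture for the Hitchin component $\Hit$, the cell of dimension $8|\chi|$ that parametrizes convex real projective structures on $S$. Ouyang and Tamburelli \cite{OT} proved that the limits of the associated Blaschke metrics are exactly the mixed structures, which are flat on a subsurface and laminar elsewhere. The Blaschke metric forgets the argument of the Pick differential, so the space they compactify is the quotient of $\Hit$ by a circle action. Its lengths are also not eigenvalues, and they asked how its limits compare with those of the Hilbert metric.

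In this paper we describe the limits of the eigenvalues themselves. Let $\ell_\rho(\gamma)$ be the logarithm of the largest eigenvalue of $\rho(\gamma)$. The numbers $\ell_\rho(\gamma)$ and $\ell_\rho(\gamma^{-1})$ determine all three eigenvalues. Adding to $\Hit$ the projective limits of the functions $\ell_\rho$ thus gives Parreau's Weyl chamber length compactification $\overline{\Hit}$ \cite{Par12}, on which the mapping class group acts continuously. Our first result is the following.

\begin{bigthm}\label{A}
$\partial\overline{\Hit}=\Pp\Mix$.
\end{bigthm}

\noindent Here $\Mix$ is the space of nonzero functions
\[
L(\gamma)=\ell_q(\gamma)+i(\lambda,\gamma)+\varphi(\gamma),
\]
where $\ell_q$ is the length for the Finsler metric with triangular unit balls induced by a meromorphic cubic differential $q$ on a subsurface, $\lambda$ is a measured lamination on the complement, and $\varphi\in H^1(S,\R)$ satisfies $|\varphi|\le\frac13 i(\lambda,\cdot)$. The precise definition is in Section \ref{sec:mixed}, where we also check that $L$ determines these data. We then find the topology of the compactification.

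\begin{bigthm}\label{B}
The space $\overline{\Hit}$ is homeomorphic to a closed ball of dimension $8|\chi|$, with interior $\Hit$. The classes $[\ell_q]$, with $q$ a nonzero holomorphic cubic differential on all of $S$, form an open dense subset of the boundary sphere.
\end{bigthm}

The proof of Theorem \ref{A} follows the Blaschke metrics at the same time. This recovers the fact that their limits are mixed structures and answers the question above.

\begin{bigthm}\label{C}
There is a universal constant $\kappa$ with the following property. Suppose that $s_n\to\infty$ and $\ell_{\rho_n}/s_n\to\ell_q+i(\lambda,\cdot)+\varphi$. Along a subsequence, the length spectra of the Blaschke metrics, divided by $s_n$, converge to that of a mixed structure with flat part $\frac12|q|^{2/3}$ and with laminar part $\lambda'$ satisfying $\kappa^{-1}i(\lambda,\cdot)\le i(\lambda',\cdot)\le\kappa\, i(\lambda,\cdot)$.
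\end{bigthm}

The closest earlier results concern sequences whose conformal structures converge. Loftin, Tamburelli and Wolf \cite{LTW} computed the limits of eigenvalues along rays of cubic differentials. Reid \cite{Rei26} interpreted them as Finsler lengths, allowed the conformal structure to vary in a convergent way, and later proved that $\ell_q$ determines $q$ \cite{Rei25}. He conjectured that these metrics are open and dense in a compactification with the three features above, and he suggested that the whole boundary should consist of mixed structures. Theorems \ref{A} and \ref{B} confirm this. For punctured surfaces, Parreau \cite{Par22} described the limits in certain cones of Fock--Goncharov coordinates by complexes that are partly flat and partly trees. Mixed structures go back to Duchin, Leininger and Rafi \cite{DLR}. For $\mathrm{PSL}(2,\R)\times\mathrm{PSL}(2,\R)$, mixed structures appear in \cite{BIPP} and a closed ball compactification in \cite{MOT}.

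To prove Theorem \ref{A} we extract a flat piece, as in \cite{OT}, and show that what remains is laminar because it has no area. Mixed structures are then realized by cataclysms, in the sense of Thurston \cite{Thu} and Dreyer \cite{Dre}. For Theorem \ref{B} we adapt Thurston's idea \cite{Thu} of extending shear coordinates to infinity. For a suitable lamination, the coordinates of Bonahon and Dreyer \cite{BD} fill a half-space, and this gives a map from a closed ball onto $\overline{\Hit}$. The map is not injective in general. We prove that its fibres are convex and conclude with Edwards' cell-like approximation theorem. The positive expansion of the holonomy used here is due to Fock and Goncharov \cite{FG} for finite triangulations and to Barman and Gupta \cite{BG} for laminations. The resulting convexity of lengths is due to Gupta \cite{Gup}.

\section{Geodesic currents}\label{sec:currents}

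We fix an auxiliary hyperbolic metric on $S$. We write $\gamma^\pm\in\partial\Gamma$ for the attracting and repelling points of $\gamma$. For a function $L$ on $\Gamma$ we set $\bar L(\gamma)=\frac12(L(\gamma)+L(\gamma^{-1}))$, and we symmetrize distances in the same way.

We use the following standard facts on geodesic currents \cite{Bon88,Ota}. The intersection form $i$ is continuous. A sequence of currents converges if and only if its intersection numbers with all closed curves converge. A current is a measured lamination if and only if its self-intersection vanishes. Finally, by recurrence, the geodesics with a given endpoint form a null set for every current, once the axis ending at that point (if there is one) is removed.

A representation $\rho\in\Hit$ preserves a convex cone $\hat\Omega\subset\R^3$ over a strictly convex domain $\Omega\subset\R\Pp^2$ with $C^1$ boundary $\partial\Omega\cong\partial\Gamma$. For $x\in\partial\Gamma$, choose a nonzero vector $v_x\in\partial\hat\Omega$ over $x$ and a functional $\alpha_x$, positive on $\hat\Omega$, with $\alpha_x(v_x)=0$. For $\{u,u'\}\cap\{w,w'\}=\emptyset$ put
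\[
\CR_\rho(u,u';w,w')=\log\frac{\alpha_u(v_w)\,\alpha_{u'}(v_{w'})}{\alpha_u(v_{w'})\,\alpha_{u'}(v_w)} .
\]
Symmetrizing this cross-ratio gives a current $\mu_\rho$ without atoms such that $i(\mu_\rho,\cdot)=\bar\ell_\rho$ and
\begin{equation}\label{eq:box}
|\CR_\rho(u,u';w,w')|\le4\,\mu_\rho([u,u']\times[w,w'])
\end{equation}
whenever the two arcs are disjoint \cite{Lab1,MZ}. It is the Crofton measure of the Hilbert metric \cite{Ale}: the distance between two points of $\Omega$ is the mass of the lines separating them. If $\ell_{\rho_n}/s_n\to L$, then $\mu_{\rho_n}/s_n$ converges to a current $\mu_L$ with $i(\mu_L,\cdot)=\bar L$.

Call a point of $\partial\Gamma$ \emph{generic} if its stabilizer is trivial. The next lemma is a limiting form of the classical relation between periods and cross-ratios (compare \cite{Rei25}).

\begin{lemma}\label{lm:cr}
Suppose that $\ell_{\rho_n}/s_n\to L$. On generic points, $\CR_{\rho_n}/s_n$ converges to a function that depends only on $L$. The same holds for the logarithm of any Laurent monomial in the $\alpha_u(v_w)$, $u\neq w$, that is invariant under rescaling each $\alpha_u$ and each $v_w$.
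\end{lemma}

\begin{proof}
We have $\alpha_{\gamma^-}\circ\rho(\gamma)=e^{\ell_\rho(\gamma)}\alpha_{\gamma^-}$. Applying this for $\delta$ and for $\gamma$ to the top eigenvector of $\rho(\gamma\delta)$ and to its image under $\rho(\delta)$, we get
\[
\ell_\rho(\gamma\delta)-\ell_\rho(\gamma)-\ell_\rho(\delta)=\CR_\rho\big(\gamma^-,\delta^-;(\delta\gamma)^+,(\gamma\delta)^+\big).
\]
Choose $\gamma_k,\delta_k$ with $(\gamma_k^-,\gamma_k^+)\to(u,w')$ and $(\delta_k^-,\delta_k^+)\to(u',w)$. The four arguments on the right then tend to $u,u',w,w'$. Replace them by their limits one at a time. By \eqref{eq:box}, the error is at most $16\mu_\rho(K_k)$, where the compact sets $K_k$ do not depend on $\rho$ and shrink to a set of geodesics with an endpoint in $\{u,u',w,w'\}$. Hence $\mu_L(K_k)\to0$, and the desired limit is $\lim_k\,(L(\gamma_k\delta_k)-L(\gamma_k)-L(\delta_k))$. The logarithm of an invariant monomial is a linear combination of terms $\CR_\rho(u,u_0;w,w_0)$, for auxiliary generic points $u_0,w_0$.
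\end{proof}

\section{Finsler metrics induced by cubic differentials}\label{sec:mixed}

A cubic differential $q$ defines a flat cone metric and an asymmetric Finsler metric,
\[
h_q=\tfrac12|q|^{2/3},\qquad F_q(v)=\max\{\Ree\zeta : \zeta^3=q(v,v,v)\}.
\]
The second is due to Reid \cite{Rei26}. The two are uniformly comparable.

Let $\Cc$ be a geodesic multicurve and let $W$ be a union of components of $S\setminus\Cc$ such that every curve of $\Cc$ bounds $W$ on at least one side. We allow $W=\emptyset$ and $W=S$, and we put $Z=S\setminus W$. A \emph{flat piece} $(W,q)$ consists of a complex structure on $W$ whose ends are punctures, together with a holomorphic cubic differential $q$ that is nonzero on every component and has poles of order at most $2$ at the punctures. It is considered up to isotopy.

Let $U\subset\widetilde S$ be a component of the preimage of $W$. Each boundary geodesic $b$ of $U$ corresponds to a point of the metric completion of $U$. We write $d_q(b,b')$ for the $F_q$-distance from one such point to another. If the geodesic $\gamma$ lies in $W$, let $\ell_q(\gamma)$ be the infimum of the $F_q$-lengths of the loops in $W$ homotopic to it. Otherwise, each arc of $\gamma\cap W$ lifts to an arc from some $b$ to some $b'$, and $\ell_q(\gamma)$ is the sum of the numbers $d_q(b,b')$. In particular $\ell_q$ vanishes on curves in $Z$.

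\begin{defi}
An \emph{asymmetric mixed structure} consists of a flat piece $(W,q)$, a measured lamination $\lambda$ supported in $Z$, and a class $\varphi\in H^1(S,\R)$ with $|\varphi(\gamma)|\le\frac13i(\lambda,\gamma)$ for all $\gamma$. Its length function is $\ell_q+i(\lambda,\cdot)+\varphi$. We denote by $\Mix$ the set of nonzero such functions.
\end{defi}

For example, if $\lambda$ is a weighted nonseparating curve, then crossing it in the two directions has two costs, whose ratio lies in $[\frac12,2]$.

\begin{prop}\label{prop:unique}
The length function $L$ determines $(W,q,\lambda,\varphi)$.
\end{prop}

\begin{proof}
Let $(W',q',\lambda',\varphi')$ have the same length function. The curves of $\partial W$ have length zero, so they miss $W'$, and conversely. Thus a component of $W$ is either a component of $W'$ or disjoint from $W'$. In the second case $\bar L=i(\lambda',\cdot)$ would take arbitrarily small values on its non-peripheral curves, whereas $\ell_q$ is bounded below on them. So $W=W'$, and $\ell_q=\ell_{q'}$ on curves in $W$.

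For $W=S$, this forces $q=q'$ by \cite{Rei25}. Otherwise, turn the punctures of a component of $W$ into orbifold points of order $4$, and take a finite regular cover by a closed surface. Both differentials lift to holomorphic ones. The lifts have the same length function, because the length of a class is the infimum of the lengths of the classes in the punctured cover that map to it. By \cite{Rei25} they differ by a biholomorphism isotopic to the identity. Such a map is unique, so it commutes with the deck group. It descends to a map inducing the identity on the orbifold fundamental group, and this map is isotopic to the identity of the punctured surface \cite{MH}. Hence $q=q'$. Finally, $\lambda$ and $\varphi$ are given by the symmetric and antisymmetric parts of $L-\ell_q$.
\end{proof}

\section{Affine spheres and the Hitchin component}\label{sec:affine}

The cone $\hat\Omega$ contains a canonical hyperbolic affine sphere, which we identify with $\Omega$. Its Blaschke metric $h$ and its Pick differential $q$ descend to $S$, and the conformal class of $h$ together with $q$ parametrizes $\Hit$ \cite{Lab2,Lof}. We normalize $q$ so that the \c{T}i\c{t}eica surface, parametrized up to scale by $(e^{\Ree z},e^{\Ree\omega z},e^{\Ree\omega^2z})$ with $\omega=e^{2\pi i/3}$, has $q=dz^3$ and $h=h_q$. By \cite[\S3.1]{OT}, the metric $h$ on $S$ is negatively curved, and
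\begin{equation}\label{eq:area}
h>h_q,\qquad \Area(S,h)\le\Area(S,h_q)+2\pi|\chi| .
\end{equation}

For points $p,p'$ of the affine sphere, the Danciger--Stecker distance is
\[
d(p,p')=\max_{x\in\partial\Gamma}\log\frac{\alpha_x(p')}{\alpha_x(p)} .
\]
It is the path metric of an asymmetric Finsler norm $F$. Projective segments are geodesics in both directions, $\bar d$ is the Hilbert distance, and the closed geodesic in the class $\gamma$ has length $\ell_\rho(\gamma)$, which is minimal in that class \cite[\S2]{Rei26}.

The space $\overline{\Hit}$ is compact and metrizable. A sequence $\rho_n$ converges to a boundary point $[L]$ if and only if $\ell_{\rho_n}/s_n\to L\ne0$ pointwise for some $s_n\to\infty$. A subset of $\Hit$ on which every $\ell_\rho(\gamma)$ is bounded is relatively compact \cite{Par12}.

\subsection{Some estimates}

\begin{lemma}\label{lm:est}
There is a universal constant $\kappa$ such that:
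\begin{enumerate}
\item[(i)] $\kappa^{-1}|v|_h\le F(v)\le\kappa|v|_h$;
\item[(ii)] $d(p,p')\le2d(p',p)+\kappa$;
\item[(iii)] the ratios $F/F_q$ and $h/h_q$ at a point tend to $1$, uniformly in $\rho$, as the $h_q$-distance from that point to the zeros of $q$ tends to infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (iii) is proved in \cite[\S4]{Rei26}. Pointed properly convex domains form a compact space modulo $\SL(3,\R)$ by Benz\'ecri's theorem, and the affine sphere depends continuously on the domain \cite{BH}. This gives (i). It also shows that the convex body $(p-\hat\Omega)\cap(\hat\Omega-p)$ has volume bounded above and below. Let $\|\cdot\|_p$ be the norm with this unit ball. Then $e^{d(p,p')}$ is the operator norm of the identity from $\|\cdot\|_{p'}$ to $\|\cdot\|_p$. Replace the two unit balls by their John ellipsoids. The logarithms $t_1\ge t_2\ge t_3$ of the singular values of the identity then satisfy $d(p,p')=t_1+O(1)$, $d(p',p)=-t_3+O(1)$ and $t_1+t_2+t_3=O(1)$. This gives (ii).
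\end{proof}

\section{Degeneration of length spectra}\label{sec:deg}

This section proves one inclusion in Theorem \ref{A}, and Theorem \ref{C}. We first extract a flat piece. We then show that geodesics enter and leave it through its punctures, so that its contribution splits off. The remainder is laminar because it is carried by a region of negligible area.

\begin{thm}\label{thm:limit}
If $s_n\to\infty$ and $\ell_{\rho_n}/s_n\to L$, then $L$ is the length function of an asymmetric mixed structure.
\end{thm}

We write $h_n,q_n,F_n,d_n,\mu_n$ for the objects attached to $\rho_n$. We pass to subsequences freely, so that countably many bounded quantities may be assumed to converge. Given a flat piece, let $W_\eps$ be the set of points of $W$ at $h_q$-distance at least $\eps$ from the zeros and the punctures.

\subsection{The flat piece}

\begin{prop}\label{prop:flat}
After isotopies, there is a flat piece $(W,q)$ such that $F_n/(s_nF_q)\to1$ and $h_n/(s_n^2h_q)\to1$ uniformly on each $W_\eps$, and
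\[
\lim_{\eps\to0}\limsup_{n\to\infty}\ s_n^{-2}\Area(S\setminus W_\eps,h_n)=0 .
\]
\end{prop}

\begin{proof}
Fix a finite filling set $\mathcal G$ of closed curves. By Lemma \ref{lm:est}, their $h_n$-geodesics have length $O(s_n)$. They cut $S$ into disks, so the isoperimetric inequality gives $\Area(S,h_n)=O(s_n^2)$. Hence the differentials $\hat q_n=q_n/s_n^3$ have bounded flat area.

We may assume that the conformal structures converge to a stable curve \cite{DM}. By the mean value inequality, $\hat q_n$ converges on compact subsets of its smooth part to a holomorphic differential $q$. This has finite area, hence poles of order at most $2$. Let $W$ be the union of the components of the smooth part on which $q\not\equiv0$.

We claim that no area is lost at the nodes. Near a node the $n$-th surface is the annulus $\{xy=t_n,\ |x|,|y|\le1\}$, and $\hat q_n=f_n\,(dx/x)^3$ with $f_n$ bounded. If $c_n$ is the constant Laurent coefficient of $f_n$, then $|f_n-c_n|\le C(|x|+|y|)$. Some curve of $\mathcal G$ crosses the annulus and has bounded flat length, so $|c_n|^{1/3}\log(1/|t_n|)$ is bounded. Hence $|c_n|^{2/3}\log(1/|t_n|)\to0$, and the region $|x|,|y|\le\eta$ has flat area $O(\eta^{2/3})+o(1)$. Together with \eqref{eq:area}, this gives the statement on areas. Lemma \ref{lm:est}(iii) gives the convergence on $W_\eps$.

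It remains to control the markings. An essential simple closed curve of $W$, peripheral or not, has an annular neighbourhood whose width for $\hat q_n$ is bounded below. Its image in $S$ therefore has bounded intersection number with $\mathcal G$, and lies in finitely many isotopy classes. Applying this to the boundary curves and to a filling system of $W$, we see that the embeddings of a compact core of $W$ lie in finitely many isotopy classes. After passing to a subsequence and applying isotopies, we may regard $W$ as a fixed geodesic subsurface of $S$.
\end{proof}

In the rest of this section, lengths and currents attached to $\rho_n$ are divided by $s_n$, and areas by $s_n^2$. The constants $C$ are independent of $n$ and $\eps$.

Let $U$ be a component of the preimage of $W$, and let $U_\eps\subset U$ be the preimage of $W_\eps$. For small $\eps$, we call the components of $\widetilde S\setminus U_\eps$ \emph{holes}. Each zero of $q$ gives a disk. Each boundary geodesic $b$ of $U$ gives a hole $H_b^\eps$, which contains the half-plane beyond $b$.

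Choose $\eps_n\to0$ so slowly that the convergence in Proposition \ref{prop:flat} is uniform on $W_{\eps_n}$. Let $P_b$, which depends on $n$ and $U$, be the point of $\partial H_b^{\eps_n}$ on a fixed ray towards the puncture. One turn around the puncture at that level costs $O(\eps_n)$. So any fixed compact subset of $\partial H_b^\eps$ is within distance $C\eps$ of $P_b$ for large $n$.

\begin{lemma}\label{lm:neck}
\begin{enumerate}
\item[(i)] If $\gamma$ lies in $W\cup\Cc$, then $L(\gamma)=\ell_q(\gamma)$.
\item[(ii)] For distinct $b,b'\subset\partial U$, we have $d_n(P_b,P_{b'})\to d_q(b,b')$.
\item[(iii)] Let $p_n,p_n'$ be at bounded distance and lie eventually in $H_b^\eps$ and $H^\eps_{b'}$, for every $\eps$. Then the segment $[p_n,p'_n]$ passes within $o(1)$ of $P_b$, and then within $o(1)$ of $P_{b'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The upper bounds in (i) and (ii) hold because $F_q$-lengths can be approximated by paths that avoid the zeros and the punctures. In particular $L$ vanishes on $\Cc$.

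Fix $\eps$ and consider a path of bounded length. Each time it meets a hole, delete the part up to its last visit to that hole. What remains is a sequence of arcs in $U_\eps$. All of them, except perhaps the first and the last, join distinct holes. Distinct singular points are a definite distance apart, so there are at most $C$ arcs. Joining their endpoints to the singular points gives a path in the completion of $U$, whose $F_q$-length exceeds the original length by at most $C\eps+o(1)$. We apply this to a period of the closed geodesic of $\gamma$ starting in $U_\eps$, and to $[P_b,P_{b'}]$. This gives the lower bounds in (i) and (ii).

Now apply the construction to $[p_n,p_n']$. The first arc starts on $\partial H_b^\eps$ and the last one ends on $\partial H^\eps_{b'}$. The arcs have hyperbolic length bounded in terms of $\eps$. The holes other than $H_b^\eps$ have uniformly bounded nearest point projections to $b$. So the initial point of the first arc projects to within bounded distance of the projection of $H_{b'}^\eps$. It therefore stays in a compact subset of $\partial H_b^\eps$, and is within $C\eps$ of $P_b$ for large $n$. The same argument applies to the other end.
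\end{proof}

The closed projective geodesics representing $\Cc$ have length $o(1)$, so they eventually miss every $W_\eps$. Let $Z_n$ be the union of the complementary components of these geodesics that correspond to $Z\setminus\Cc$. Then $\Area(Z_n,h_n)\to0$.

For each lift $b$ of a curve of $\Cc$, let $Q_b$ be the point where the corresponding line of the $n$-th domain meets a fixed axis that crosses it. Let $\beta$ generate the stabilizer of $b$. Any other axis crossing $b$ lies between the $\beta^{j}$- and $\beta^{-j}$-translates of the first, for some $j$ independent of $n$. So $Q_b$ is well defined up to $o(1)$. If $\gamma$ crosses $\Cc$, then
\begin{equation}\label{eq:sum}
L(\gamma)=\sum\lim_n d_n(Q_b,Q_{b'}),
\end{equation}
where $b,b'$ run over the consecutive lifts crossed in one period. If $b,b'$ bound a lift $U$ of $W$, Lemma \ref{lm:neck} gives
\begin{equation}\label{eq:split}
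\lim_n d_n(Q_b,Q_{b'})=k^+(b,U)+d_q(b,b')+k^-(b',U),
\end{equation}
where $k^+(b,U)=\lim d_n(Q_b,P_b)$ and $k^-(b,U)=\lim d_n(P_b,Q_b)$. These numbers are $\Gamma$-invariant.

\subsection{The laminar piece}

Put $R=L-\ell_q$. This function vanishes on curves in $W$ and equals $L$ on curves in $Z$. On the other curves it is a sum of limits of distances, by \eqref{eq:sum} and \eqref{eq:split}. Lemma \ref{lm:est}(ii), applied to each term, shows that
\begin{equation}\label{eq:two}
0\le R(\gamma)\le2R(\gamma^{-1}).
\end{equation}

\begin{lemma}\label{lm:crofton}
There is a current $\lambda$ supported in $Z$ with $\bar R=i(\lambda,\cdot)$. If $R=0$, then $\mu_L$ is carried by the geodesics contained in $W$.
\end{lemma}

\begin{proof}
Write $\mu=\mu_L$. Its support does not cross $\Cc$. Let $U$ be any component of the preimage of $S\setminus\Cc$, and let $b,b'\subset\partial U$ be distinct. Let $m(b,b')$ be the $\mu$-mass of the geodesics in $U$ that separate $b$ from $b'$. For a small box $N_b$ around $b$, take the limit in $n$ of the $\mu_n$-mass of the lines in $N_b$ that pass on the $U$-side of $Q_b$. Let $e(b,U)$ be the limit of this number as $N_b$ shrinks to $b$. By Crofton's formula it is unchanged when $Q_b$ moves by $o(1)$, so it is $\Gamma$-invariant. The two numbers $e(b,\cdot)$ add up to $\mu(\{b\})$.

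A line outside $N_b\cup N_{b'}$ that crosses $[Q_b,Q_{b'}]$ either separates $b$ from $b'$, or crosses or is asymptotic to one of them. Lines of the second kind lie in a fixed compact $\mu$-null set. Crofton's formula thus gives
\begin{equation}\label{eq:crofton}
\lim_n\bar d_n(Q_b,Q_{b'})=m(b,b')+e(b,U)+e(b',U).
\end{equation}
Give each side of a curve of $\Cc$ the weight $\frac12(k^++k^-)$ if it faces $W$, and the weight $e$ otherwise. Let $\lambda$ be the restriction of $\mu$ to the geodesics in $Z\setminus\Cc$, plus the curves of $\Cc$, each weighted by the sum over its two sides. Then \eqref{eq:sum}, \eqref{eq:split} and \eqref{eq:crofton} give $\bar R=i(\lambda,\cdot)$.

Suppose that $R=0$, so that $\lambda=0$. It remains to show that $e(b,U)=0$ when $U$ covers a component of $W$. Since $k^\pm=0$, the left side of \eqref{eq:crofton} equals $\bar d_q(b,b')$. Let $\beta$ generate the stabilizer of $b$, and put $b_j=\beta^jb'$. Then $m(b',b_j)\le2m(b,b')$. By the projection argument of Lemma \ref{lm:neck}, a path of bounded $F_q$-length between $b'$ and $b_j$ must enter $H_b^\eps$ when $j$ is large. Hence $\liminf_j\bar d_q(b',b_j)\ge2\bar d_q(b,b')$. Applying \eqref{eq:crofton} to both pairs, we obtain
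\[
2m(b,b')+2e(b,U)+2e(b',U)\le2m(b,b')+2e(b',U).\qedhere
\]
\end{proof}

\begin{lemma}\label{lm:lam}
The current $\lambda$ is a measured lamination, and $R-\bar R$ is a homomorphism.
\end{lemma}

\begin{proof}
Suppose that $i(\lambda,\lambda)>0$. Then the support of $\mu_L$ contains two crossing geodesics $g,g'$ in a lift of $Z\setminus\Cc$, neither of them asymptotic to a lift of $\Cc$. Choose axes $A_1,A_2$ on either side of $g$, and axes $A_1',A_2'$ on either side of $g'$. Take them so close to $g$ and $g'$ that no lift of $\Cc$ crosses two of the four. In the $n$-th domain they bound a quadrilateral, which lies over $Z_n$.

The geodesics separating $A_1$ from $A_2$ have positive $\mu_L$-mass, and likewise for $A_1',A_2'$. By Crofton's formula, opposite sides of the quadrilateral stay a definite distance apart. By Besicovitch's inequality, its area is bounded below. Now take a filling system of closed geodesics that contains $\Cc$ and the projections of the four axes. Only finitely many of its lifts cross two of these axes, and this number does not depend on $n$. So the quadrilateral is cut into boundedly many pieces, each of which embeds in $Z_n$. This contradicts $\Area(Z_n)\to0$.

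For the second claim, put $a_n(p,p')=d_n(p,p')-d_n(p',p)$. This is additive along projective segments. Consider a triangle of area at most $\pi r^2$. Since $h_n$ is negatively curved, each of its points is within $r$ of a side. By Sperner's lemma, one point is within $r$ of all three sides. So the sum of $a_n$ around the triangle is $O(r)$. The same then holds for convex polygons with boundedly many sides.

Given $\gamma,\delta\in\Gamma$, take a filling system of closed geodesics containing $\gamma$, $\delta$, $\gamma\delta$ and $\Cc$. It cuts $S$ into boundedly many convex polygons with boundedly many sides. Define a $1$-cochain $z_n$ as follows. On the edges inside $Z_n$ it is $a_n$, and on $\Cc$ it is zero. On the remaining edges it is $f(\text{end})-f(\text{start})$, where $f$ vanishes at interior vertices and equals $k^--k^+$, for the relevant side, at vertices on $\Cc$.

The sum of $z_n$ around each polygon tends to zero. By \eqref{eq:sum} and \eqref{eq:split}, its values on $\gamma$, $\delta$ and $\gamma\delta$ tend to those of $2(R-\bar R)$. The cycle $(\gamma\delta)-\gamma-\delta$ bounds a combination of polygons with bounded coefficients, and the claim follows.
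\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
We have $L=\ell_q+i(\lambda,\cdot)+\varphi$ with $\varphi=R-\bar R$. Inequality \eqref{eq:two} says precisely that $|\varphi|\le\frac13i(\lambda,\cdot)$.
\end{proof}

\subsection{Comparison with the Blaschke metrics}

\begin{proof}[Proof of Theorem \ref{C}]
By Proposition \ref{prop:unique}, the flat piece and the lamination found above are those of the statement. The proofs of Lemma \ref{lm:neck} and of the first claim of Lemma \ref{lm:crofton} apply equally to $h_n$. One replaces $F_q$ by $h_q$, projective lines by $h_n$-geodesics, and $\mu_n$ by the Liouville current of $h_n$, which satisfies Crofton's formula \cite{Ota}. So the Blaschke lengths converge to the $h_q$-length plus $i(\lambda',\cdot)$, for a current $\lambda'$ supported in $Z$.

Let $\gamma$ cross $\Cc$. By Lemma \ref{lm:neck}(iii), both $i(\lambda,\gamma)$ and $i(\lambda',\gamma)$ are limits of the sum of the distances from each point $P_b$ where $\gamma$ leaves $W$ to the next such point where it returns. The distances are measured with $\bar d_n$ and with $h_n$ respectively, between the same points. For $\gamma$ in $Z$, both numbers are limits of the full lengths, and for $\gamma$ in $W$ both vanish. Lemma \ref{lm:est}(i) now gives the two inequalities. By continuity $i(\lambda',\lambda')\le\kappa^2i(\lambda,\lambda)=0$, so $\lambda'$ is a measured lamination.
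\end{proof}

\section{Shear coordinates}\label{sec:shear}

\subsection{The Bonahon--Dreyer parametrization}

Let $\Lambda$ be a maximal geodesic lamination. Its complementary triangles in $\widetilde S$ are called \emph{plaques}. A co-oriented leaf $g$, with left endpoint $x$ and right endpoint $y$, splits $\R^3$ as
\[
\R v_x\oplus(\ker\alpha_x\cap\ker\alpha_y)\oplus\R v_y .
\]
A \emph{frame} of $g$ is an adapted basis $(e_1,e_2,e_3)$ of unit volume in which the vectors $v_z$, for $z$ ahead of $g$, have positive coordinates. A side of a plaque has a unique frame in which the third vertex is $[e_1\pm e_2+e_3]$. Sides will always be framed in this way. For parallel co-oriented leaves, with $g'$ ahead of $g$, let $M(g,g')$ be the matrix whose columns are the frame of $g'$ written in the frame of $g$.

Enter a plaque $T$ through the side $(x,y)$, and let $z$ be its third vertex. Put
\[
X=e^{\tau(T)}=\frac{\alpha_x(v_y)\alpha_y(v_z)\alpha_z(v_x)}{\alpha_x(v_z)\alpha_y(v_x)\alpha_z(v_y)} .
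\]
In the frame of $(x,y)$, the functional $\alpha_z$ is proportional to $(X,-1-X,1)$. A direct computation (compare \cite{FG}) shows that the matrices for leaving through $(x,z)$ and through $(z,y)$ are
\begin{equation}\label{eq:tri}
X^{1/3}\begin{pmatrix}X^{-1}&1+X^{-1}&1\\0&1&1\\0&0&1\end{pmatrix},
\qquad
X^{-1/3}\begin{pmatrix}1&0&0\\1&1&0\\1&1+X&X\end{pmatrix}.
\end{equation}

By \cite[\S5.1]{BD}, there are \emph{slithering maps} in $\SL(3,\R)$ that take the splitting of $g$ to that of $g'$ and compose along ordered triples of leaves. For two sides of a plaque $T$, the slithering map is the unipotent map $\Sigma_T$ that fixes the flag at their common vertex. In general it is the ordered product of the $\Sigma_T$ over the plaques between $g$ and $g'$, and $\sum_T\|\Sigma_T-I\|<\infty$.

The frame of $g'$ differs from the slithered frame of $g$ by a positive diagonal matrix $D(g,g')$. These matrices are multiplicative, and across a plaque $D$ is the diagonal part of \eqref{eq:tri}. If $g,g'$ are the facing sides of plaques $T,T'$, we put $\sigma(T,T')=\log D(g,g')\in\R^3$. Up to sign conventions, $\sigma_1-\sigma_2$ and $\sigma_2-\sigma_3$ are the shearing invariants of \cite{BD}.

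\begin{thm}[\cite{BD}]\label{thm:BD}
The map $\rho\mapsto(\tau,\sigma)$ is a homeomorphism from $\Hit$ onto an open convex cone $\Pc$ in a vector space $E$ of dimension $8|\chi|$. Moreover:
\begin{enumerate}
\item[(i)] $E$ contains $(0,\delta)$ whenever $\delta$ is a $\Gamma$-invariant function on pairs of plaques that is additive along ordered triples and satisfies $\delta_1+\delta_2+\delta_3=0$ and $\delta_j(T',T)=-\delta_{4-j}(T,T')$.
\item[(ii)] The logarithms of the two ratios of consecutive eigenvalues extend continuously to oriented currents. On a transverse measure $\nu$ for the orientation cover of $\Lambda$, they are the algebraic intersection numbers of $\nu$ with the two shearing cycles, and so they are linear on $E$.
\item[(iii)] $\Pc$ is the subset of $E$ where all these linear functions are positive.
\end{enumerate}
\end{thm}

We write $\rho_\xi$ for the representation with coordinates $\xi\in\Pc$.

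A \emph{path} from $(g,i)$ to $(g',j)$ assigns a \emph{level} in $\{1,2,3\}$ to each leaf between $g$ and $g'$, starting with $i$ and ending with $j$. The level is constant apart from finitely many jumps, each across a plaque. At each jump the path also selects one monomial of the corresponding off-diagonal entry of \eqref{eq:tri}. Its \emph{weight} $w_p$ is the logarithm of the product of these monomials and of the relevant diagonal entries of $D$ on the stretches between jumps. For sides $g,g'$, it is a linear function on $E$.

\begin{lemma}[compare \cite{BG,Gup}]\label{lm:paths}
We have $M(g,g')_{ij}=\sum_pe^{w_p}$, where $p$ runs over the paths from $(g,i)$ to $(g',j)$.
\end{lemma}

\begin{proof}
Slither the frame of $g$ to all leaves between $g$ and $g'$. The resulting frames form a bounded family. Let $N_T$ be the matrix of $\Sigma_T$ in the slithered frame of the side through which $T$ is entered. Then $\sum_T\|N_T-I\|<\infty$, and $N_T$ is a diagonal conjugate of the unipotent part of \eqref{eq:tri}.

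For any finite set of plaques, $M(g,g')D(g,g')^{-1}$ is the ordered product of their matrices $N_T$, alternating with matrices for the gaps between them. The total distance of the gap matrices from $I$ tends to zero as the finite set exhausts all plaques. So $M(g,g')=(\prod_TN_T)D(g,g')$. All entries are nonnegative, and expanding the product gives the lemma.
\end{proof}

If the axis of $\gamma$ crosses a side $g$, then $M(g,\gamma g)$ is conjugate to $\rho(\gamma)$. Hence
\begin{equation}\label{eq:trace}
e^{\ell_{\rho_\xi}(\gamma)}\le\tr\rho_\xi(\gamma)=\sum_pe^{w_p(\xi)}\le3e^{\ell_{\rho_\xi}(\gamma)},
\end{equation}
where $p$ runs over the $\gamma$-periodic paths, weighted over one period. Applying this to powers of $\gamma$ shows that $\ell_{\rho_\xi}(\gamma)$ is convex in $\xi$, as in \cite{Gup}.

\subsection{Realization of mixed structures}

Let $(\lambda,\varphi)$ satisfy $|\varphi|\le\frac13i(\lambda,\cdot)$, and suppose that $\Lambda$ contains the support of $\lambda$. Let $a(T,T')$ be the $\lambda$-mass of the leaves separating two plaques. Fix a plaque $T_0$ and put
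\[
u(T)=\inf_{\gamma\in\Gamma}\big(\tfrac13a(T,\gamma T_0)+\varphi(\gamma)\big),\qquad f(T,T')=u(T')-u(T).
\]
The infimum is finite because $a(T_0,\gamma T_0)\ge i(\lambda,\gamma)$. We have $f(T,\gamma T)=\varphi(\gamma)$ and $|f|\le a/3$. So $a+3f$ and $a-3f$ are transverse measures for the orientation cover of $\Lambda$, exchanged by the covering involution. The function
\begin{equation}\label{eq:delta}
\delta=(a+f,\,-2f,\,-a+f)
\end{equation}
defines a vector of $E$, and $\delta_1\ge\delta_2\ge\delta_3$. Two transverse measures on the same oriented lamination have algebraic intersection zero. So all the linear functions in Theorem \ref{thm:BD}(ii) vanish on $\delta$, and $\Pc+\R\delta=\Pc$.

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{thm:limit}, we only have to realize a given asymmetric mixed structure $(W,q,\lambda,\varphi)$.

\emph{Part I.} We find $\rho_n$ and $s_n\to\infty$ with $\ell_{\rho_n}/s_n\to\ell_q$, such that the limit current $\mu$ is carried by the geodesics in $W$. If $W=\emptyset$, a constant sequence works.

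Otherwise pinch $\Cc$ to obtain a stable curve $X_0$, with the given complex structure on $W$ and any complex structure on the other components. Extended by zero, $q$ is a section of the cube of the dualizing sheaf that vanishes at the nodes. This sheaf has no first cohomology \cite{DM}. So $q$ extends to a holomorphic family $q_t$ on the curves $X_t$ obtained by opening each node as $xy=t$. We take $t>0$ and mark $X_t$ continuously. Near a node $q_t=O(|x|+|y|)(dx/x)^3$. Crossing the region $|x|,|y|\le\eta$ radially therefore costs $O(\eta^{1/3})$, and a turn along $|x|=|y|$ costs $o(1)$. It follows that $\limsup_{t\to0}\ell_{q_t}\le\ell_q$.

For fixed $t$, the length function of the representation with data $(X_t,s^3q_t)$, divided by $s$, tends to $\ell_{q_t}$ as $s\to\infty$ \cite{LTW,Rei26}. A diagonal sequence thus has a limit $L\le\ell_q$, and its flat piece is $(W,q)$. By \eqref{eq:two} we get $R=0$, and Lemma \ref{lm:crofton} gives the claim about $\mu$.

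\emph{Part II.} Choose $\Lambda$ and $\delta$ as above. Let $\xi_n$ be the coordinates of $\rho_n$, and let $\rho_n'$ have coordinates $\xi_n+s_n\delta$. We show that $\ell_{\rho_n'}/s_n\to\ell_q+i(\lambda,\cdot)+\varphi$.

If the axis of $\gamma$ is a leaf of $\Lambda$, the eigenvalues of $\gamma$ do not change, by Theorem \ref{thm:BD}(ii). Otherwise we use \eqref{eq:trace}. Since $\delta_1\ge\delta_2\ge\delta_3$, the weight of each periodic path increases by at most $s_n(i(\lambda,\gamma)+\varphi(\gamma))$. Equality holds if the path has level $1$ on all leaves of $\lambda$. This proves the upper bound, and it also settles the case $i(\lambda,\gamma)=0$.

For the lower bound, take leaves $g_0,\dots,g_r=\gamma g_0$ of $\lambda$ that cross the axis in this order, with left endpoints $x_j$ and right endpoints $y_j$. Choose the vectors so that $v_{x_r}=\rho_n(\gamma)v_{x_0}$. The periodic paths that have level $1$ on these leaves contribute to $\tr\rho_n(\gamma)$ the amount
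\[
\prod_{j<r}\frac{\alpha_{y_j}(v_{x_{j+1}})}{\alpha_{y_j}(v_{x_j})}
=\exp\Big(\ell_{\rho_n}(\gamma)-\sum_{j<r}\CR_{\rho_n}(\gamma^-,y_j;x_{j+1},x_j)\Big).
\]
The boxes $[\gamma^-,y_j]\times[x_j,x_{j+1}]$ have disjoint interiors. They lie in the compact set $K$ of those geodesics in $[\gamma^-,y_r]\times[x_0,x_r]$ that cross, or share an endpoint with, a leaf of $\lambda$ between $g_0$ and $g_r$. By \eqref{eq:box}, the contribution is at least $\exp(\ell_{\rho_n}(\gamma)-4\mu_{\rho_n}(K))$.

Keep $g_0$ fixed and let the $g_j$ exhaust a dense set of leaves of $\lambda$. The same bound then holds for the paths that have level $1$ on all leaves of $\lambda$. Therefore
\[
\ell_{\rho_n'}(\gamma)\ge\ell_{\rho_n}(\gamma)+s_n\big(i(\lambda,\gamma)+\varphi(\gamma)\big)-4\mu_{\rho_n}(K)-\log3 .
\]
A geodesic in a lift of $W$ belongs to $K$ only if it is asymptotic to a lift of $\Cc$. So $\mu(K)=0$, and $\mu_{\rho_n}(K)=o(s_n)$.
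\end{proof}

\section{Topology of the compactification}\label{sec:ball}

Let $\lambda_0$ be the stable measured lamination of a pseudo-Anosov map whose singularities are all three-pronged; such maps exist by \cite{MS}. We take $\Lambda$ to be its support. It is maximal, it crosses every closed geodesic, and the vertices of its plaques are generic. The map lifts to a pseudo-Anosov map of the branched orientation cover. So the orientation cover of $\Lambda$ has a unique transverse measure up to scale, and this measure is invariant under the covering involution.

The two linear functions in Theorem \ref{thm:BD}(ii) therefore coincide, and $\Pc$ is a half-space:
\[
\Pc=\{\Theta>0\},\qquad\Theta(\xi)=i(\mu_{\rho_\xi},\lambda_0).
\]
Put $\Ac=\{\Theta=1\}$, an affine space of dimension $N=8|\chi|-1$.

\subsection{A map from the closed ball}

By \eqref{eq:trace}, for $\xi\in\Pc$ we have
\[
L_\xi(\gamma):=\lim_{t\to\infty}t^{-1}\ell_{\rho_{t\xi}}(\gamma)=\max_pw_p(\xi).
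\]
By convexity, the convergence is locally uniform in $\xi$. Also $i(\mu_{L_\xi},\lambda_0)=\Theta(\xi)$, so $L_\xi\neq0$.

Let $\mathbb B$ be the one-point compactification of $\Ac\times(0,\infty]$, with added point $*$. It is a closed ball with boundary sphere $\partial\mathbb B=\Ac\cup\{*\}$. Define $\Pi\colon\mathbb B\to\overline{\Hit}$ by
\[
\Pi(\xi,t)=\rho_{t\xi},\qquad\Pi(\xi,\infty)=[L_\xi],\qquad\Pi(*)=[i(\lambda_0,\cdot)] .
\]

\begin{lemma}\label{lm:Pi}
The map $\Pi$ is continuous and onto. The fibre through $*$ is a point. Two points $\xi,\xi'\in\Ac\subset\partial\mathbb B$ have the same image if and only if $L_\xi=L_{\xi'}$.
\end{lemma}

\begin{proof}
The last two claims follow from $i(\mu_{L_\xi},\lambda_0)=1$. Continuity away from $*$ follows from the locally uniform convergence above, and surjectivity will follow from continuity. It is enough to consider interior points $\xi_n\in\Pc$ that tend to $*$ and satisfy $\ell_{\rho_{\xi_n}}/s_n\to L\neq0$, and to show that $[L]=\Pi(*)$.

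We first show that $|\xi_n|=O(s_n)$. If not, fix $\xi_0\in\Pc$ and let $\eta$ be a limit of the unit vectors in the directions $\xi_n-\xi_0$, along a subsequence with $|\xi_n|/s_n\to\infty$. Then $\Theta(\eta)\ge0$, so the ray $\xi_0+\R_{\geq0}\eta$ lies in $\Pc$. Convexity on the segments $[\xi_0,\xi_n]$ gives $\ell_{\rho_{\xi_0+r\eta}}\le\ell_{\rho_{\xi_0}}$ for all $r\geq0$. This is impossible, since the ray leaves every compact set.

If $i(\mu_L,\lambda_0)>0$, then $\Theta(\xi_n)/s_n$ has a positive limit. So $\xi_n/\Theta(\xi_n)$ is bounded and $\Theta(\xi_n)\to\infty$, which contradicts $\xi_n\to*$. Hence $i(\mu_L,\lambda_0)=0$, and $\mu_L$ is a multiple of $\lambda_0$. Now $\bar L$ vanishes on no closed curve, and it is not bounded below on them by a positive constant. So the flat piece of $L$ is empty. By unique ergodicity, the measures $a\pm3f$ of Section \ref{sec:shear} coincide. Thus $\varphi=0$, and $L$ is a multiple of $i(\lambda_0,\cdot)$.
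\end{proof}

\begin{prop}\label{prop:fibres}
The fibres of $\Pi$ in $\Ac\subset\partial\mathbb B$ are compact and convex. There is a linear subspace $E_0\subset E$ of dimension at most $N-5$ that contains $\xi-\xi'$ whenever $\xi,\xi'$ lie in the same fibre.
\end{prop}

\begin{proof}
Compactness follows from Lemma \ref{lm:Pi}. Suppose that $L_\xi=L_{\xi'}$. By Lemma \ref{lm:cr}, the limiting cross-ratios of vertices of plaques agree for $\xi$ and $\xi'$. In particular, $\xi$ and $\xi'$ have the same coordinates $\tau$.

\emph{Convexity.} A \emph{node} is a pair consisting of a side and a level. It is \emph{outer} if the level is $1$ or $3$. For nodes $n,n'$, let $M(n,n')$ be the corresponding matrix entry. Let $m_\xi(n,n')$ be the largest weight at $\xi$ of a path from $n$ to $n'$. By Lemma \ref{lm:paths}, only finitely many paths attain it, and it is the limit of $t^{-1}\log M(n,n')$ at $t\xi$.

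At an outer node, the frame vector is a multiple of some $v_x$, and the dual covector is a multiple of some $\alpha_y$. So for three ordered outer nodes with $M(n,n')\ne0$, the ratio
\[
M(n,n'')M(n'',n')/M(n,n')
\]
is either identically zero or the exponential of a cross-ratio. Call an ordered chain of outer nodes $n_0,\dots,n_k$ \emph{tight} if $\sum_jm_\xi(n_{j-1},n_j)=m_\xi(n_0,n_k)>-\infty$. It follows that $\xi$ and $\xi'$ have the same tight chains.

We claim that if two outer nodes $n,n'$ are joined by a path, then they are joined by a path that is optimal for both $\xi$ and $\xi'$. Let $J$ be the finite set of plaques at which some optimal path from $n$ to $n'$, for $\xi$ or for $\xi'$, jumps. Among the tight chains from $n$ to $n'$ whose intermediate nodes lie on sides of plaques of $J$, choose a maximal one. Join its consecutive nodes by $\xi$-optimal paths. The result is optimal, so it jumps only in $J$. By maximality, it has level $2$ on every intermediate side of a plaque of $J$ that does not occur in the chain. Its levels are thus determined by the chain. The same reasoning for $\xi'$ gives the same levels. At each jump, the better of the available monomials in \eqref{eq:tri} depends only on $\tau$. This proves the claim.

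The function $\eta\mapsto m_\eta(n,n')$ is convex. It is bounded below by the weight of the common optimal path, with equality at $\xi$ and $\xi'$. So it is affine on $[\xi,\xi']$.

Now let $g$ be a side that crosses the axis of $\gamma$. The leaves $g$ and $\gamma g$ share no endpoint, so both kinds of matrices \eqref{eq:tri} occur between them. Hence all entries of $M(g,\gamma g)$ are positive, and
\[
L_\eta(\gamma)=\lim_{k\to\infty}\tfrac1k\,m_\eta\big((g,1),(\gamma^kg,1)\big).
\]
So $L_\eta(\gamma)$ is affine on $[\xi,\xi']$, and therefore constant.

\emph{Directions.} Fix plaques $T,T'$. Since $\sum\|N_{T''}-I\|<\infty$, only finitely many plaques $T''$ between them have an off-diagonal monomial of $N_{T''}$ that is at least $1$ at $\xi$ or at $\xi'$. Subdivide at these plaques. Let $g=(x,y)$ and $g'=(x',y')$ be the facing sides of two consecutive plaques of the subdivision, with third vertices $z,z'$. Between them, the constant path is optimal from each level to itself. So at both $\xi$ and $\xi'$, the value of $\sigma_1-\sigma_3$ on these two plaques is the rescaled limit of the logarithm of
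\[
\frac{M(g,g')_{11}}{M(g,g')_{33}}=\frac{\alpha_y(v_{x'})\,\alpha_{y'}(v_{z'})\,\alpha_{x'}(v_{y'})\,\alpha_x(v_z)}{\alpha_{y'}(v_{x'})\,\alpha_y(v_z)\,\alpha_x(v_{y'})\,\alpha_{x'}(v_{z'})} .
\]
By Lemma \ref{lm:cr}, these values agree. Since $D$ is multiplicative and the coordinates $\tau$ agree, $(\sigma_1-\sigma_3)(T,T')$ also takes the same value at $\xi$ and $\xi'$. Thus $\xi-\xi'$ lies in $E_0=\{\sigma_1-\sigma_3=0\}$.

The real transverse cocycles $c$ of $\Lambda$ form a space of dimension $3|\chi|$ \cite{Bon96}. The vectors $\delta=(c,0,-c)$ form a subspace of $E$ that meets $E_0$ trivially. So $\dim E_0\le5|\chi|\le N-5$.
\end{proof}

\subsection{Shrinking the fibres}

We use Edwards' theorem \cite[Theorem 24.3]{Dav} in the following form. Let $\pi$ be a cell-like map from a closed manifold of dimension at least $5$ onto a finite-dimensional metric space $Y$. Suppose that any two maps of a $2$-disk into $Y$ can be approximated by maps with disjoint images. Then $\pi$ is a uniform limit of homeomorphisms.

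\begin{proof}[Proof of Theorem \ref{B}]
Let $Y=\partial\overline{\Hit}$, and let $\pi\colon\partial\mathbb B\to Y$ be the restriction of $\Pi$. It is cell-like by Lemma \ref{lm:Pi} and Proposition \ref{prop:fibres}, and $N\ge15$.

We check that $Y$ has finite dimension. Given $\eps>0$, cover $Y\setminus\{\pi(*)\}$ by open sets whose preimages lie in convex subsets of $\Ac$ with image of diameter less than $\eps$. Take a partition of unity $\psi_j$ subordinate to a locally finite star refinement, and points $\xi_j\in\Ac$ over the members of the refinement. Then $s=\sum\psi_j\xi_j$ is a map to $\Ac$ such that $\pi s$ is $\eps$-close to the identity. Its fibres have diameter at most $2\eps$. So compact subsets of $Y\setminus\{\pi(*)\}$ have dimension at most $N$, and hence $\dim Y\le N$.

Next take two maps of a disk into $Y$. Since $\pi$ is cell-like, they lift approximately to $\partial\mathbb B$ \cite[\S16]{Dav}. We may take the lifts to be piecewise linear, with images $\Delta_1,\Delta_2\subset\Ac$. The set $\Delta_1-\Delta_2+E_0$ has dimension at most $N-1$. So there are arbitrarily small vectors $v$ parallel to $\Ac$ outside this set. For such $v$, the sets $\pi(\Delta_1)$ and $\pi(\Delta_2+v)$ are disjoint, by Proposition \ref{prop:fibres}.

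By Edwards' theorem, $\pi$ is a uniform limit of homeomorphisms $\pi_k$. In particular $Y$ is a sphere. Its homeomorphism group is locally contractible \cite{EK}, so the maps $\pi_{k+1}\pi_k^{-1}$ are isotopic to the identity through smaller and smaller isotopies. We obtain a continuous family of maps $\pi_r\colon\partial\mathbb B\to Y$, $0\le r\le1$, that are homeomorphisms for $r<1$ and satisfy $\pi_1=\pi$. In polar coordinates on $\mathbb B$, the formula $(r,\theta)\mapsto(r,\pi_r(\theta))$ defines a continuous map onto the cone over $Y$ with the same fibres as $\Pi$. So $\overline{\Hit}$ is homeomorphic to this cone, which is a closed ball, and $\Hit$ corresponds to its interior.

It remains to study the set of boundary points with $W=S$. At such a point $\bar L$ is comparable to hyperbolic length, so $i(\mu_L,\nu)>0$ for every nonzero measured lamination $\nu$. If $W\ne S$, this fails for a curve of $\Cc$ or for $\lambda$. The condition is open, because the space of projective measured laminations is compact.

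For density, note first that the points with $W=\emptyset$ form a compact set, parametrized by the projective classes of the pairs $(\lambda,\varphi)$. Its dimension is at most $(3|\chi|-1)+(|\chi|+2)<N$, so it is nowhere dense in $Y$. If density failed, there would thus be a nonempty open subset of $\Ac$ at each point $\xi$ of which $L_\xi(c)=0$ for some simple closed curve $c$.

The three constant $c$-periodic paths have weights $w_1,w_2,w_3$ that add up to zero, and each is at most $L_\xi(c)$. So $L_\xi(c)=0$ forces $w_1(\xi)=0$. The vector \eqref{eq:delta} attached to $(\lambda_0,0)$ is parallel to $\Ac$, and $w_1$ takes on it the value $i(\lambda_0,c)>0$. Hence $\{w_1=0\}$ is a hyperplane of $\Ac$. Countably many hyperplanes cannot cover an open set.
\end{proof}

\begin{thebibliography}{BIPP}

\bibitem[Ale]{Ale} R. Alexander, \emph{Planes for which the lines are the shortest paths between points}, Illinois J. Math. 22 (1978).

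\bibitem[BG]{BG} P. Barman and S. Gupta, \emph{Entropy and domination for quasi-Hitchin representations}, arXiv:2608.27939.

\bibitem[BH]{BH} Y. Benoist and D. Hulin, \emph{Cubic differentials and finite volume convex projective surfaces}, Geom. Topol. 17 (2013).

\bibitem[Bo88]{Bon88} F. Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988).

\bibitem[Bo96]{Bon96} F. Bonahon, \emph{Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form}, Ann. Fac. Sci. Toulouse 5 (1996).

\bibitem[BD]{BD} F. Bonahon and G. Dreyer, \emph{Hitchin characters and geodesic laminations}, Acta Math. 218 (2017).

\bibitem[BIPP]{BIPP} M. Burger, A. Iozzi, A. Parreau and M. B. Pozzetti, \emph{Weyl chamber length compactification of the $\mathrm{PSL}(2,\R)\times\mathrm{PSL}(2,\R)$ maximal character variety}, arXiv:2112.13624.

\bibitem[Dav]{Dav} R. J. Daverman, \emph{Decompositions of manifolds}, Academic Press, 1986.

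\bibitem[DM]{DM} P. Deligne and D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES 36 (1969).

\bibitem[Dre]{Dre} G. Dreyer, \emph{Thurston's cataclysms for Anosov representations}, preprint, 2013.

\bibitem[DLR]{DLR} M. Duchin, C. Leininger and K. Rafi, \emph{Length spectra and degeneration of flat metrics}, Invent. Math. 182 (2010).

\bibitem[EK]{EK} R. D. Edwards and R. C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).

\bibitem[FG]{FG} V. Fock and A. Goncharov, \emph{Moduli spaces of convex projective structures on surfaces}, Adv. Math. 208 (2007).

\bibitem[Gup]{Gup} S. Gupta, \emph{Length-convexity and domination for Hitchin representations}, arXiv:2610.24606.

\bibitem[La1]{Lab1} F. Labourie, \emph{Cross ratios, surface groups, $\mathrm{PSL}(n,\R)$ and diffeomorphisms of the circle}, Publ. Math. IH\'ES 106 (2007).

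\bibitem[La2]{Lab2} F. Labourie, \emph{Flat projective structures on surfaces and cubic holomorphic differentials}, Pure Appl. Math. Q. 3 (2007).

\bibitem[Lof]{Lof} J. Loftin, \emph{Affine spheres and convex $\R\Pp^n$-manifolds}, Amer. J. Math. 123 (2001).

\bibitem[LTW]{LTW} J. Loftin, A. Tamburelli and M. Wolf, \emph{Limits of cubic differentials and buildings}, arXiv:2208.07532.

\bibitem[MH]{MH} C. Maclachlan and W. J. Harvey, \emph{On mapping-class groups and Teichm\"uller spaces}, Proc. London Math. Soc. 30 (1975).

\bibitem[MOT]{MOT} G. Martone, C. Ouyang and A. Tamburelli, \emph{A closed ball compactification of a maximal component via cores of trees}, Algebr. Geom. Topol. 24 (2024).

\bibitem[MZ]{MZ} G. Martone and T. Zhang, \emph{Positively ratioed representations}, Comment. Math. Helv. 94 (2019).

\bibitem[MS]{MS} H. Masur and J. Smillie, \emph{Quadratic differentials with prescribed singularities and pseudo-Anosov diffeomorphisms}, Comment. Math. Helv. 68 (1993).

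\bibitem[Ota]{Ota} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990).

\bibitem[OT]{OT} C. Ouyang and A. Tamburelli, \emph{Limits of Blaschke metrics}, Duke Math. J. 170 (2021).

\bibitem[Pa12]{Par12} A. Parreau, \emph{Compactification d'espaces de repr\'esentations de groupes de type fini}, Math. Z. 272 (2012).

\bibitem[Pa22]{Par22} A. Parreau, \emph{Invariant weakly convex cocompact subspaces for surface groups in $A_2$-buildings}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem[Re25]{Rei25} C. Reid, \emph{Boundary currents of Hitchin components}, arXiv:2504.12294.

\bibitem[Re26]{Rei26} C. Reid, \emph{Limits of convex projective surfaces and Finsler metrics}, J. Geom. Anal. 36 (2026); section numbers refer to arXiv:2309.10290.

\bibitem[Thu]{Thu} W. P. Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.

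\end{thebibliography}

\end{document}
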